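# Local Large Deviations from the Circular Law

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider an $N\times N$ matrix with independent entries of variance $1/N$, each the sum of a sub-Gaussian variable and an independent complex Gaussian. We prove a large deviation principle for the eigenvalues in a window of radius $r$ inside the spectrum, on every scale $N^{-1/2}\ll r\ll1$. The speed is $(Nr^2)^2$ and the rate is the Coulomb energy, exactly as for Ginibre's ensemble. In particular, a disk of radius $r$ is empty with probability $\exp(-(\frac14+o(1))N^2r^4)$. The same principle holds for a Ginibre matrix plus any bounded deterministic matrix. The proof rests on a finite $N$ estimate which shows that, locally and to leading exponential order, these eigenvalues obey the Gibbs law of a Coulomb gas.

## 1. Introduction

Let $G$ be an $N\times N$ matrix of independent centered complex Gaussians of variance $1/N$. Its eigenvalues form a Coulomb gas and fill the unit disk uniformly. A disk of radius $r$ in the interior holds about $R^2=Nr^2$ of them. Rider [R] computed the fluctuations of such counts and of other linear statistics, and suggested that the Gaussian answers should indicate the order and shape of fluctuations in general ensembles. This paper confirms that suggestion for the largest local fluctuations, those comparable to the mean.

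Typical fluctuations are by now well studied. The central limit theorem of Rider and Virág [RV] extends to independent entries on all mesoscopic scales [CES1, CES2]. The microscopic correlations are universal [MO], also for deformed Ginibre matrices [ASS], and the eigenvalues are hyperuniform [CEK].

Exact results on rare events have relied on the explicit eigenvalue density. For Ginibre's ensemble there are the global large deviation principle [BZ, PH], hole probabilities [GHS, F, AR, Ch], and the large charge fluctuations of [JLM, Sh]. Beyond it, the eigenvalues are not Lipschitz functions of the entries, an obstacle noted in [CHM]. Large deviations of the spectral radius for non-Gaussian entries are studied in [H]. The events considered here have probabilities $e^{-cR^4}$, far below the polynomial errors of local laws and moment comparisons.

We first treat
$$X=A+G$$
with $A$ deterministic, and write $\lambda_1,\dots,\lambda_N$ for its eigenvalues. For a square matrix $B$ of size at most $N$, set
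$$H_B(z,q)=(B-z)^*(B-z)+q,\qquad \Phi_B(z)=\tfrac12\max_{q\ge0}\{\log\det H_B(z,q)-Nq\}.\tag{1.1}$$
Let $q_B(z)\in[0,1]$ be the maximizer. The function $\Phi=\Phi_A$ is the logarithmic potential of a measure $\nu=\Delta\Phi/2\pi$ of mass $N$. This is the usual deterministic approximation to the spectrum, the Brown measure of $A$ plus a circular element [BC, Z].

The matrix $A$, a point $z_0$ and a radius $r$ may all depend on $N$. We assume that $r\to0$, that $Nr^2\to\infty$, and that for a fixed $K\ge1$:

* **(A1)** $|z_0|\le K$ and $q_A(z_0)\ge 1/K$.
* **(A2)** The singular values of $A$ satisfy $\sum_{s_i>K}s_i^2\le KNr^3$.

The first condition puts $z_0$ in the bulk. The second holds if $\|A\|\le K$, and the extra room is for random $A$. Near $z_0$ the measure $\nu$ then has a smooth density $\nu'$ of order $N$ (Lemma 8.1).

Our finite $N$ estimate concerns the Coulomb Hamiltonian
$$\mathcal H(\lambda)=-\sum_{i\ne j}\log|\lambda_i-\lambda_j|+2\sum_i\Phi(\lambda_i).$$
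For an ordered $k$-tuple $S$ of distinct indices and $z\in\mathbb C^k$, let $\lambda^{S\to z}$ be the configuration in which $\lambda_S$ is replaced by $z$.

**Theorem 1.1.** *For any $L\ge1$ and $\varepsilon>0$ there is $\varepsilon_0>0$ with the following property. If $N$ is large, $Nr^2/L\le k\le\varepsilon_0N$, and $\mathcal D$ is a disk about $z_0$ of radius at most $L\sqrt{k/N}$, then*
$$\mathbb E\sum_{S:\,\lambda_S\in\mathcal D^k}\ \frac1{|\mathcal D|^{k}}\int_{\mathcal D^k}e^{\mathcal H(\lambda)-\mathcal H(\lambda^{S\to z})}\,dz\ \le\ e^{\varepsilon k^2}.$$

So a configuration whose energy can be lowered by $x$ through a local move has probability at most about $e^{-x}$, as under a Gibbs measure.

We turn to the asymptotics. Take any $R$ with $R^2\sim\pi r^2\nu'(z_0)$, and put
$$\mu_N=R^{-2}\sum_j\delta_{(\lambda_j-z_0)/r},\qquad m(dz)=\pi^{-1}d^2z .$$
For a nonnegative Radon measure $\mu$ on $\mathbb C$ define
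$$I(\mu)=\sup_{f\in C_c^\infty}\Big\{\int f\,d(\mu-m)-\frac1{8\pi}\int|\nabla f|^2\Big\}.\tag{1.2}$$
By Riesz representation, $I(\mu)$ is finite exactly when $\mu-m=\Delta\varphi/2\pi$ with $\nabla\varphi\in L^2$. In that case $I(\mu)=\frac1{2\pi}\int|\nabla\varphi|^2$, the Coulomb energy of $\mu-m$.

**Theorem 1.2.** *In the vague topology, $\mu_N$ satisfies the large deviation principle with speed $R^4$ and good rate function $I$.*

The number statistics and smooth linear statistics have explicit rates. For a bounded domain $\Omega$, let $h_\Omega\in H^1_0(\Omega)$ solve $-\Delta h_\Omega=1$. Then $T(\Omega)=\int h_\Omega$ is the torsional rigidity of $\Omega$, which is $\pi/8$ for the unit disk.

**Theorem 1.3.** *(i) For a bounded Lipschitz domain $\Omega$,*
$$R^{-4}\log\mathbb P(\text{no eigenvalue lies in }z_0+r\Omega)\to-\tfrac2\pi T(\Omega).$$
*(ii) Let $n$ be the number of eigenvalues in the open disk $D(z_0,r)$. Then $R^{-4}\log\mathbb P(n\ge aR^2)$ for $a>1$, and $R^{-4}\log\mathbb P(n\le aR^2)$ for $0<a<1$, converge to*
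$$-\tfrac14\big|2a^2\log a-(a-1)(3a-1)\big|.$$
*(iii) For $0\ne f\in C_c^\infty$, $v=\frac1{4\pi}\int|\nabla f|^2$ and $0<a<4v/\|\Delta f\|_\infty$,*
$$R^{-4}\log\mathbb P\Big(\Big|\int f\,d(\mu_N-m)\Big|\ge a\Big)\to-\frac{a^2}{2v}.$$

For Ginibre's ensemble, (i) and (ii) agree with [AR] and [Sh]. In (iii), $v$ is the Rider–Virág variance. Our last result is the universality statement for the circular law.

**Theorem 1.4.** *Fix $t\in(0,1]$ and a centered sub-Gaussian variable $\xi$, real or complex, with $\mathbb E|\xi|^2=1$. Let $\xi_{ij}$ be independent copies of $\xi$, independent of $G$, and let*
$$X=\sqrt{(1-t)/N}\,(\xi_{ij})+\sqrt t\,G .$$
*For fixed $|z_0|<1$ and any $N^{-1/2}\ll r\ll1$, the conclusions of Theorems 1.2 and 1.3 hold with $R^2=Nr^2$.*

**Remark.** No moments of $\xi$ beyond the second are matched to the Gaussian, $\xi$ may be discrete, and $t$ may be arbitrarily small. Universality should not be expected for $r$ of order one, where already the variance involves the fourth cumulant [CES1]. We do not treat $t=0$, real matrices, or the edge.

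Direct estimates of the exact formulas lose a factor $e^{Ck^2}$, which is as large as the effect to be measured. The new step removes this loss. A correlation of $k$ characteristic polynomials is log-subharmonic in the deformation, and our crude bound for it persists under perturbations $\sqrt{N/k}$ times larger than those that matter. Hadamard's three circles theorem then turns $Ck^2$ into $o(k^2)$.

Section 2 contains the formulas, and Section 3 proves Theorem 1.1. The two halves of Theorem 1.2 are in Sections 4 and 5. Sections 6 and 7 prove Theorems 1.3 and 1.4. The properties of $\Phi$ are collected in an appendix.

## 2. Correlation Formulas

Throughout, $N$ is large and the constants $C,c$ depend only on the fixed parameters. The letter $G$ denotes a Gaussian matrix of whatever size is needed, always with entry variance $1/N$. We write $\|\cdot\|_1$ and $\|\cdot\|_2$ for the trace and Hilbert–Schmidt norms, and
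$$V(w)=\prod_{i<j}(w_i-w_j),\qquad \Xi=\sum_j\delta_{\lambda_j},\qquad \Xi^S=\sum_{j\notin S}\delta_{\lambda_j},\qquad \tau=\sqrt{k/N}.$$

A *frame* is an orthonormal system $\mathbf u=(u_1,\dots,u_k)$ in $\mathbb C^N$, viewed as an $N\times k$ matrix. Let $A_j$ be the compression of $A$ to $\{u_1,\dots,u_j\}^\perp$, with $A_0=A$. Put $n_j=N-j+1$, and let $du_j$ be the uniform probability on the unit sphere of $\{u_1,\dots,u_{j-1}\}^\perp$. For $w\in\mathbb C^k$ define
$$\kappa_w(d\mathbf u)=\prod_{j=1}^k\frac{N^{n_j}}{\pi(n_j-1)!}\,e^{-N\|(A_{j-1}-w_j)u_j\|^2}\,du_j .$$
The partial Schur decomposition (see [EKS] and [MO, Section 4]) gives, for measurable $\Theta\ge0$,
$$\mathbb E\sum_S\Theta(\lambda_S,\Xi^S)=\int_{\mathbb C^k}|V(w)|^2\int\mathbb E\Big[\Theta(w,\Xi')\prod_j|\det(X'-w_j)|^2\Big]\kappa_w(d\mathbf u)\,dw .\tag{2.1}$$
Here $X'=A_k+G$, and $\Xi'$ is its eigenvalue counting measure. Now define
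$$Z(B;z)=\mathbb E\prod_{j=1}^k|\det(B+G-z_j)|^2,$$
$$J(w;z)=|V(z)|^2e^{2\sum_j(\Phi(w_j)-\Phi(z_j))}\int Z(A_k;z)\,\kappa_w(d\mathbf u).$$
By (2.1), $J(z;z)$ is the $k$-point correlation function $\rho_k(z)$, and
$$\mathbb E\sum_{S:\,\lambda_S\in\mathcal D^k}e^{\mathcal H(\lambda)-\mathcal H(\lambda^{S\to z})}=\int_{\mathcal D^k}J(w;z)\,dw.\tag{2.2}$$
Our aim is to show that $J(w;z)$ hardly depends on $w$. Three lemmas prepare for this. In each, $B$ has size $n\in[N/2,N]$.

**Lemma 2.1.** *The measure $\frac{N^n}{\pi(n-1)!}e^{-N\|(B-w)u\|^2}du$ has mass at most $\sqrt Ne^{-2\Phi_B(w)}$. Suppose that $q_B(w)\ge c$. Then its mass is at least $c'\sqrt Ne^{-2\Phi_B(w)}$. Moreover, after normalization it is at most $C$ times the law of $g/\|g\|$, where $g$ is complex Gaussian with covariance $H_B(w,q_B(w))^{-1}$.*

*Proof.* Let $H=H_B(w,q_B(w))$ and $x=Nu^*Hu/n$. The law of $g/\|g\|$ is $\det H\,(u^*Hu)^{-n}du$. Our measure has density
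$$e^{-2\Phi_B(w)}\,\frac{n^ne^{-n}}{\pi(n-1)!}\,e^{-n(x-1-\log x)}$$
with respect to it. The last factor is at most one, and Stirling's formula gives the first claim.

If $q_B(w)\ge c$, then $\operatorname{Tr}H^{-1}=N$ and $\|H^{-1}\|\le C$. So $g^*Hg$ and $\|g\|^2$ have means $n$ and $N$, and variances $O(N)$. Hence $x=1+O(N^{-1/2})$ with probability at least $1/2$, and the last factor has mean bounded below. ∎

**Lemma 2.2.** *If $\|B\|_1\le K'N$, $|z_j|\le K'$ and $k\le N$, then*
$$Z(B;z)\le (C/\tau)^{k^2}e^{2\sum_j\Phi_B(z_j)},\qquad C=C(K').$$

*Proof.* Let $\mathbf B=B\otimes1-1\otimes\operatorname{diag}(z_j)$. The duality formula for Gaussian matrices [G, LZ] states that
$$Z(B;z)=\mathbb E\det\begin{pmatrix}\mathbf B&1\otimes Q\\-1\otimes Q^*&\mathbf B^*\end{pmatrix},$$
where $Q$ is $k\times k$ with independent complex Gaussian entries of variance $1/N$. Apply Fischer's inequality to the Gram matrix of the two block columns, and then Cauchy–Schwarz. It remains to bound $\mathbb E\det(\mathbf B^*\mathbf B+1\otimes P)$, where $P=QQ^*$, and the same expression with $\mathbf B^*$ in place of $\mathbf B$. The two cases are identical.

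Put $q_j=q_B(z_j)$, $H_j=H_B(z_j,q_j)$, $\mathbf H=\bigoplus_jH_j$ and $Y=P-\operatorname{diag}(q_j)$. With $\omega(x)=x-\log(1+x)$,
$$\log\det(\mathbf H+1\otimes Y)=\log\det\mathbf H+\sum_jY_{jj}\operatorname{Tr}H_j^{-1}-\operatorname{Tr}\omega\big(\mathbf H^{-1/2}(1\otimes Y)\mathbf H^{-1/2}\big).$$
The middle term is at most $N\operatorname{Tr}Y$. Indeed, $\operatorname{Tr}H_j^{-1}=N$ if $q_j>0$, while $\operatorname{Tr}H_j^{-1}\le N$ and $Y_{jj}\ge0$ if $q_j=0$.

There is a subspace of dimension at least $N/4$ on which $\|Bv\|\le4K'\|v\|$. On it, all the quadratic forms $H_j$ are bounded by $C$. We have $\omega(x)\ge c\min(x^2,|x|)$ and $\min(x^2,|x|)\ge\tau|x|-\tau^2$. So the min-max principle, applied to the positive and negative eigenvalues separately, gives
$$\operatorname{Tr}\omega(\cdots)\ge cN\tau\|Y\|_1-ck^2.$$

The density of $P$ on the positive cone is proportional to $e^{-N\operatorname{Tr}P}$. Translating and rescaling $Y$, we obtain
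$$\mathbb E\det(\mathbf B^*\mathbf B+1\otimes P)\le e^{2\sum_j\Phi_B(z_j)}\,(C/\tau)^{k^2}\,\frac{\int_{Y=Y^*}e^{-\|Y\|_1}dY}{\int_{P>0}e^{-\operatorname{Tr}P}dP}.$$
In eigenvalue coordinates, the last ratio is a ratio of Gram determinants of monomials. The denominator is $\prod_{j<k}j!^2$. The numerator is at most $\prod_{j<k}2(2j)!$ by Hadamard's inequality. So the ratio is at most $C^{k^2}$. ∎

**Lemma 2.3.** *For any $Y$, the function $\zeta\mapsto\log Z(B+\zeta Y;z)$ is subharmonic on $\mathbb C$, and*
$$|\log Z(B+Y;z)-\log Z(B;z)|\le2\sqrt{Nk}\,\|Y\|_1 .$$

*Proof.* $Z$ is the squared $L^2$ norm of $\Psi=\prod_j\det(B+G-z_j)$, which is holomorphic in $B$. This gives the first claim.

For the second it suffices to take $Y=s\,uv^*$ with unit vectors $u,v$. The polynomial $\Psi$ has degree at most $k$ in the standard complex Gaussian $g=\sqrt N\,u^*Gv$. Orthogonality of the monomials gives $\|\partial_g\Psi\|_{L^2}\le\sqrt k\,\|\Psi\|_{L^2}$. Hence $|\partial_s\log Z|\le2\sqrt{Nk}$. ∎

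## 3. The Exchange Estimate

**Proposition 3.1.** *For any $L,M,\varepsilon$ there is $\varepsilon_0>0$ such that, for $Nr^2/L\le k\le\varepsilon_0N$ and $w,w',z\in D(z_0,L\tau)^k$,*
$$J(w';z)\le e^{\varepsilon k^2}J(w;z)+\tau^{-2k}e^{-Mk^2}.\tag{3.1}$$
*Also, with $C$ depending only on $K$ and $L$,*
$$J(w;z)\le\tau^{-2k}|V(z/\tau)|^2e^{Ck^2}.\tag{3.2}$$

*Proof.* Let $\bar\kappa_w$ be the probability on frames obtained by normalizing the factors of $\kappa_w$ one after another. Define
$$F(\mathbf u)=\log Z(A_k;z)-2\sum_j\Phi(z_j)+k^2\log\tau,\qquad F'(\mathbf u)=2\sum_j(\Phi-\Phi_{A_{j-1}})(z_0).$$
Lemma 2.1 gives the mass of each factor. Lemma 8.1(c) lets us replace $w_j$ by $z_0$ in $(\Phi-\Phi_{A_{j-1}})(w_j)$ at cost $O(k\tau)$. Therefore
$$J(w;z)=\tau^{-2k}|V(z/\tau)|^2\,e^{O(k\log k+k^2\tau)}\int e^{F+F'}d\bar\kappa_w.\tag{3.3}$$
By Lemmas 2.2 and 8.1(c), $F\le Ck^2$ and $|F'|\le Ck^2$. This proves (3.2).

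Fix a large $M'$ and put $\hat F=\max(F,-M'k^2)+F'$. We show that $\hat F$ is essentially a constant that does not depend on $w$.

*Step 1. For any $\Lambda$ and $\varepsilon$, if $\tau$ is small enough, then*
$$\|\mathbf u-\mathbf u'\|_2\le\Lambda k/\sqrt N\quad\Longrightarrow\quad|\hat F(\mathbf u)-\hat F(\mathbf u')|\le\varepsilon k^2.\tag{3.4}$$

The hypothesis gives $\|\mathbf u-\mathbf u'\|_1\le\Lambda k\tau$. For each $j$, rotation through the principal angles gives a unitary $O$ that takes the span of $u_1,\dots,u_j$ to that of $u_1',\dots,u_j'$, with $\|O-1\|_1\le C\Lambda k\tau$. By (A2),
$$A=\bar A+\tilde A,\qquad\|\bar A\|\le K,\qquad\|\tilde A\|_1\le Nr^3\le Ck\tau .$$
Thus $A_j(\mathbf u')$ is unitarily equivalent to $A_j(\mathbf u)+Y_j$, where $\|Y_j\|_1\le C_1k\tau$ and $C_1\ge1$ depends on $\Lambda$. By Lemma 8.1(b), $F'$ changes by $O(C_1k^2\tau)$.

For $F$, consider the subharmonic function
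$$h(\zeta)=\log Z(A_k(\mathbf u)+\zeta Y_k;z)-2\sum_j\Phi(z_j)+k^2\log\tau .$$
It satisfies $h(0)=F(\mathbf u)$ and $h(1)=F(\mathbf u')$. Let $\delta\in(0,1)$.

* On $|\zeta|=\delta/C_1$, Lemma 2.3 gives $h\le F(\mathbf u)+2\delta k^2$.
* On $|\zeta|=1/(C_1\tau)$ we have $\|\zeta Y_k\|_1\le k$, so Lemmas 2.2 and 8.1(c) give $h\le Ck^2$.

The three circles theorem yields
$$F(\mathbf u')\le\max(F(\mathbf u),-M'k^2)+\Big(2\delta+(C+M')\frac{\log(C_1/\delta)}{\log(1/\delta\tau)}\Big)k^2 .$$
Choose $\delta$ small and then $\tau$ small, and exchange the roles of the two frames. This proves (3.4).

*Step 2. For any $M'\ge1$ there is $\Lambda$ with the following property. If $\bar\kappa_w(\mathcal A)\ge e^{-M'k^2}$ and $\bar\kappa_{w'}(\mathcal A')\ge e^{-M'k^2}$, then some $\mathbf u\in\mathcal A$ and $\mathbf u'\in\mathcal A'$ satisfy $\|\mathbf u-\mathbf u'\|_2\le\Lambda k/\sqrt N$.*

Let $\Gamma(B,w,q)$ be the lower block row of the resolvent
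$$\mathcal G_B(w,q)=\begin{pmatrix}-i\sqrt q&B-w\\(B-w)^*&-i\sqrt q\end{pmatrix}^{-1},\tag{3.5}$$
so that $\Gamma\Gamma^*=H_B(w,q)^{-1}$. For a compression $B$ we extend $\Gamma$ by zero to an $N\times2N$ matrix. Put
$$\Gamma_0=\Gamma(A,z_0,q_A(z_0)),\qquad\Gamma_j=\Gamma(A_{j-1},w_j,q_{A_{j-1}}(w_j)).$$
Take independent standard complex Gaussian vectors $g_1,\dots,g_k\in\mathbb C^{2N}$, and define successively $u_j=\Gamma_jg_j/\|\Gamma_jg_j\|$. By Lemma 2.1, $\bar\kappa_w$ is at most $C^k$ times the law of this frame.

By Lemma 8.1(a), the resolvents are bounded and their parameters differ by $O(\tau)$. Compression changes a resolvent by rank at most $2k$. Hence $\|\Gamma_j-\Gamma_0\|\le C$ and $\|\Gamma_j-\Gamma_0\|_2^2\le Ck$. Also $\|\Gamma_j\|_2^2=N$, and
$$\|\sqrt Nu_j-\Gamma_0g_j\|\le\big|\,\|\Gamma_jg_j\|-\sqrt N\,\big|+\|(\Gamma_j-\Gamma_0)g_j\| .$$
Since $\Gamma_j$ depends only on $g_1,\dots,g_{j-1}$, Gaussian concentration gives
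$$\mathbb E\big[e^{c\|\sqrt Nu_j-\Gamma_0g_j\|^2}\,\big|\,g_1,\dots,g_{j-1}\big]\le e^{Ck}.$$
With $\mathbf g=(g_1,\dots,g_k)$, it follows that
$$\mathbb P\big(\|\sqrt N\,\mathbf u-\Gamma_0\mathbf g\|_2>\Lambda'k\big)\le e^{(C-c\Lambda'^2)k^2}.$$

For large $\Lambda'$, consider the set of $\mathbf g$ for which $\mathbf u\in\mathcal A$ and $\|\sqrt N\mathbf u-\Gamma_0\mathbf g\|_2\le\Lambda'k$. It has Gaussian measure at least $e^{-2M'k^2}$. The same holds for $w'$ and $\mathcal A'$, with the same $\Gamma_0$. By Gaussian concentration, two such sets are within distance $C\sqrt{M'}\,k$. As $\|\Gamma_0\|\le C$, Step 2 follows.

*Step 3.* Let $a$ be a median of $\hat F$ under $\bar\kappa_w$. Steps 1 and 2 show that $\bar\kappa_{w'}(\hat F>a+\varepsilon k^2)\le e^{-M'k^2}$. Hence
$$\int e^{F+F'}d\bar\kappa_{w'}\le e^{a+\varepsilon k^2}+e^{(C-M')k^2},\qquad e^a\le2\int e^{F+F'}d\bar\kappa_w+2e^{(C-M')k^2}.$$
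Insert these in (3.3), use $|V(z/\tau)|^2\le e^{Ck^2}$, and take $M'$ large. This gives (3.1), after renaming $\varepsilon$. ∎

**Proof of Theorem 1.1.** By (2.2) and (3.1), applied with $\varepsilon/2$ and $M=1$, the left side is at most $e^{\varepsilon k^2/2}\int_{\mathcal D^k}\rho_k+1$. The integral is the $k$-th factorial moment of $\Xi(\mathcal D)$.

Let $j=C_2k$ with $C_2$ a large integer. Apply (3.2) to $j$ points, with $L=1$. The Vandermonde factor is at most $(2L/\sqrt{C_2})^{j(j-1)}$, so the $j$-th factorial moment is at most one. The $k$-th is therefore at most $j^k+1=e^{o(k^2)}$. ∎

## 4. Upper Bounds

For a measure $\alpha$, write $U^\alpha=\log|\cdot|*\alpha$ and $\mathcal L(\alpha)=\int U^\alpha d\alpha$. If $\alpha$ has compact support, finite energy and total mass zero, then $-\mathcal L(\alpha)=\frac1{2\pi}\int|\nabla U^\alpha|^2$.

Let $D_s=D(z_0,s)$, and let $\chi_d$ be the uniform probability on $D(0,d)$. Put
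$$\psi=U^\Xi-\Phi,\qquad\psi_d=U^{\Xi*\chi_d}-\Phi,\qquad\mathcal O(s)=\inf_{b\in\mathbb R}\frac1{|D_s|}\int_{D_s}|\psi-b| .$$
We control $\mathcal O(s)$ by descending through the scales. Crude bounds suffice at the top.

**Lemma 4.1.** *For each $\delta>0$ there is $c>0$ such that $\mathbb P(\mathcal O(1)\ge\delta N)\le e^{-cN^2}$.*

*Proof.* We may replace $A$ by $\bar A$. Indeed, $\|\tilde A\|_2^2=o(N)$, so $\Phi$ changes by $o(N)$ uniformly (see the appendix). Also, Cauchy–Schwarz for the Gaussian shift gives $\mathbb P_A(E)\le e^{N\|\tilde A\|_2^2}\,\mathbb P_{\bar A}(E)^{1/2}$.

So assume $\|A\|\le K$. Then $\nu$ is supported in $\{|z|\le K+1\}$, and $\sum|\lambda_j|^2\le\|X\|_2^2\le CN$ outside an event of probability $e^{-N^2}$.

Take $k=dN$, with $d$ close to a small fixed constant, and let $\ell=\log(1/d)$. Replace $q$ by $q+d$ in (1.1) and use the interlacing of singular values. For all $j\le k$ and $w\in\mathbb C$ this gives
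$$-Ck\big(\ell+\log(1+|w|)\big)\le\Phi_{A_j}(w)-\Phi(w)\le Ck\ell .$$
Let $\mathcal D=D(0,K+2)$. By (2.1) and Lemmas 2.1 and 2.2, for $C'$ large and $z\in\mathcal D^k$,
$$\mathbb E\sum_SW(S,z)\le e^{Ck^2\ell},$$
where
$$\log W=2\sum_j(U^{\Xi^S}-\Phi)(z_j)-\sum_{i\in S}\Big[2(U^{\Xi^S}-\Phi)(\lambda_i)+C'k\log(1+|\lambda_i|)\Big].$$

Now choose $S$ uniformly, and choose the $z_j$ independently with law $\nu*\chi_d/N$. We use three facts:

* $\Phi$ is $N$-Lipschitz;
* $\mathcal L(\Xi*\chi_d)\ge-CN^2\ell$;
* $\sum_{i\ne j}\log|\lambda_i-\lambda_j|\le\mathcal L(\Xi*\chi_d)+CN\ell$, by subharmonicity.

On the event $\sum|\lambda_j|^2\le CN$, they show that the mean of $\log W$ over these choices is at least
$$-2d\,\mathcal L(\Xi*\chi_d-\nu)-Ck^2\ell .$$
The law of each $z_j$ has density at most $d^{-2}$. So the inequalities of Jensen and Markov give $-\mathcal L(\Xi*\chi_d-\nu)\le Cd\ell N^2$, outside an event of probability $2e^{-k^2}$.

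By Poincaré's inequality and $\|\psi_d-\psi\|_{L^1}\le CNd^2$, we then have $\mathcal O(1)\le C\sqrt{d\ell}\,N$. Take $d$ small. ∎

**Lemma 4.2.** *There are $\delta_0,c_0,C>0$ with the following property. For each small $\varepsilon>0$ there is $s_0>0$ such that, if $r\le s\le s_0$ and $0\le x\le c_0(Ns^2)^2$, then*
$$\mathbb P\Big(\mathcal O(4s)\le\delta_0Ns^2,\ \ \frac1{2\pi}\int_{D_{s/4}}|\nabla\psi_{\varepsilon s}|^2\ge x\Big)\le e^{-x+C\varepsilon^2(Ns^2)^2}.$$

*Proof.* Work on this event, and let $S$ list the eigenvalues in $D_s$. Testing $\Delta\psi=2\pi(\Xi-\nu)$ against bump functions shows that $k=|S|$ is of order $Ns^2$, if $\delta_0$ is small. We construct a move of $S$ that gains energy $x$.

Put $\chi=\chi_{\varepsilon s}$, $\sigma=\sum_{i\in S}\delta_{\lambda_i}*\chi$ and $v=U^{\Xi^S}-\Phi$. Let $\gamma$ minimize
$$\mathcal E(\gamma)=-\mathcal L(\gamma)-2\int v\,d\gamma$$
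among measures of mass $k$ on $\overline{D_{(1+\varepsilon)s}}$. By Frostman's theorem [ST, Theorem I.1.3], there is a constant $b_0$ such that $h=b_0-U^\gamma-v$ satisfies $h\ge0$ quasi-everywhere on that disk, and $h\le0$ on $\operatorname{supp}\gamma$. Consequently
$$\mathcal E(\sigma)-\mathcal E(\gamma)=-\mathcal L(\sigma-\gamma)+2\int h\,d(\sigma-\gamma)\ge\frac1{2\pi}\int|\nabla U^{\sigma-\gamma}|^2.\tag{4.1}$$

In $D_s$ the function $v$ is smooth. So $h\ge0$ everywhere in $D_s$, and $h$ is continuous there by the continuity principle for potentials [Ra, Theorem 3.1.3]. We have $\Delta h\le CN$ in $D_s$, and $\Delta h=\Delta\Phi\ge cN$ on $\{h>0\}$. In particular $h$ is subharmonic.

We claim that there is $\delta_1>0$ for which
$$\text{either}\quad h\equiv0\text{ on }D_{s/4},\qquad\text{or}\quad\inf_b\frac1{|D_s|}\int_{D_s}|h-b|\ge\delta_1Ns^2.\tag{4.2}$$
This is the nondegeneracy argument for the obstacle problem [C]. Suppose that the mean of $|h-b|$ is at most $\delta Ns^2$, with $\delta$ small. Then $h$ vanishes at some point of $D_{s/2}$, since otherwise $\Delta h\ge cN$ on all of that disk. Its mean over the disk of radius $\delta^{1/4}s$ about that point is at most $C\sqrt\delta Ns^2$. Hence $|b|\le C\sqrt\delta Ns^2$, and subharmonicity gives $h\le C\sqrt\delta Ns^2$ on $D_{s/2}$.

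If $h(y)>0$ for some $y\in D_{s/4}$, apply the maximum principle to $h-cN|\cdot-y|^2/4$ on $\{h>0\}\cap D(y,s/4)$. It gives $\sup_{D_{s/2}}h\ge cNs^2/64$, a contradiction for small $\delta$. This proves (4.2).

Now $U^{\sigma-\gamma}=(U^\sigma+v)+h-b_0$. The function $U^\sigma+v$ equals $\psi_{\varepsilon s}$ on $D_{s/2}$, and its mean oscillation on $D_s$ is at most $(16\delta_0+C\varepsilon^2)Ns^2$. In the first case of (4.2), the right side of (4.1) is at least $x$. In the second case, for small $\delta_0$ and $\varepsilon$, Poincaré's inequality shows that it is at least $c_0(Ns^2)^2\ge x$. Thus $\mathcal E(\sigma)-\mathcal E(\gamma)\ge x$.

Sample $z_1,\dots,z_k$ independently from $\gamma*\chi/k$. Convolution with $\chi$ increases logarithmic potentials, and changes $\Phi$ by $O(\varepsilon^2Ns^2)$. The omitted diagonal terms contribute $-\mathcal L(\gamma*\chi)/k+k\mathcal L(\chi)\ge-k\log(C/\varepsilon)$. So the mean of $\mathcal H(\lambda)-\mathcal H(\lambda^{S\to z})$ is at least
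$$\mathcal E(\sigma)-\mathcal E(\gamma)-C\varepsilon^2k^2-k\log(C/\varepsilon).$$
The law of $z_j$ is at most $4/\varepsilon^2$ times the uniform law on $D_{2s}$. By Jensen's inequality, the random sum in Theorem 1.1, with $\mathcal D=D_{2s}$, is therefore at least $e^{x-C\varepsilon^2k^2}$. Apply that theorem with $\varepsilon^2$ in place of $\varepsilon$, use Markov's inequality, and sum over the $O(Ns^2)$ values of $k$. ∎

**Lemma 4.3.** *There is $s_*>0$ such that, for $r\le s\le s_*$ and $x\ge CNs^2$,*
$$\mathbb P(\mathcal O(4s)>\delta_0Ns^2)\le Ce^{-c(Ns^2)^2},\qquad\mathbb P(\mathcal O(s)+\Xi(D_s)\ge x)\le Ce^{-cx^2}.$$

*Proof.* Apply Lemma 4.2 with $x=c_1(Ns^2)^2$, choosing first $c_1$ and then $\varepsilon$ small. This fixes $s_*=s_0$. By Poincaré's inequality, $\mathcal O(4s)\le\delta_0Ns^2$ then implies $\mathcal O(s/4)\le\delta_0N(s/16)^2$, outside an event of probability $e^{-c(Ns^2)^2}$. Start from Lemma 4.1 at a scale in $(s_*/16,s_*]$ and descend by factors of $16$. This gives the first bound.

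For $s\le s'\le s_*$ we have
$$\mathcal O(s)+\Xi(D_s)\le C(\mathcal O(4s')+Ns'^2).$$
To see this, bound $\Xi(D_{2s'})$ with a bump function, and split $\psi$ on $D_{2s'}$ into the potential of $(\Xi-\nu)|_{D_{2s'}}$ and a harmonic function. The first part is controlled because $\log|\cdot|$ has bounded mean oscillation, and the second by the mean value property.

Bounded mean oscillation also gives $\mathcal O(s)+\Xi(D_s)\le CN$ always. The second bound follows from the first on choosing $Ns'^2$ of order $x$, with $s'$ capped at $s_*$. ∎

**Proof of Theorem 1.2 (upper bound).** Lemma 4.3 and $\Xi(\mathbb C)=N$ give
$$\mathbb P\big(\mu_N(D(0,j))\ge Mj^2\big)\le Ce^{-cM^2j^4R^4}$$
for all $j\ge1$ and large $M$. So $\mu_N$ is exponentially tight, and it suffices to bound the probability of small neighborhoods.

Fix $\mu$ and $0<a<I(\mu)$. Choose $f$ for which the bracket in (1.2) exceeds $a$, and let $f_r=f((\cdot-z_0)/r)$. Take $s=\Lambda r$ with $\operatorname{supp}f\subset D(0,\Lambda/4)$. Integration by parts gives
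$$\frac1{2\pi}\int_{D_{s/4}}|\nabla\psi_{\varepsilon s}|^2\ \ge\ R^2\int f_r\,d(\Xi*\chi_{\varepsilon s}-\nu)-\frac{R^4}{8\pi}\int|\nabla f|^2 .$$
The right side exceeds $aR^4$ when $\varepsilon$ is small and $\mu_N$ lies in a small neighborhood of $\mu$. For large $\Lambda$, Lemmas 4.2 and 4.3 bound the probability of that neighborhood by
$$e^{-(a-C\varepsilon^2\Lambda^4)R^4}+Ce^{-c\Lambda^4R^4}.$$
Take $\Lambda$ large, then $\varepsilon$ small, and let $a\uparrow I(\mu)$.

Finally, the level sets of $I$ are closed and have locally bounded mass, so they are compact. ∎

## 5. Lower Bounds

**Proof of Theorem 1.2 (lower bound).** It suffices to treat $\mu=m+\Delta\varphi/2\pi\ge0$ with $\varphi\in C_c^\infty$. Indeed, given any $\mu$ of finite rate, mollify its potential and multiply it by $1-\theta$. The new measure is at least $\theta m$, and the new potential has bounded gradient. Subtract its mean over the annulus $\Lambda<|z|<2\Lambda$ and cut it off across that annulus. This adds $O(1/\Lambda)$ to the density, so positivity is kept. The gradients converge in $L^2$ by Poincaré's inequality on the annulus.

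Fix such a $\varphi$, supported in $D(0,\Lambda)$. Let $\gamma$ and $\sigma$ be the restrictions of $m$ and $\mu$ to that disk, so that $U^{\sigma-\gamma}=\varphi$. To *rescale* a measure will mean to push it forward by $z\mapsto(z-z_0)/r$ and divide by $R^2$.

*Step 1. A typical configuration.* The upper bound shows that $\mu_N\to m$ in probability. So there is $k\sim\Lambda^2R^2$ such that, with probability at least $c/R^2$, the disk $D_{\Lambda r}$ contains exactly $k$ eigenvalues and their rescaled counting measure is within $o(1)$ of $\gamma$. Hence there is $z\in D_{\Lambda r}^k$ whose rescaled counting measure tends to $\gamma$, and for which $\rho_k(z)\ge r^{-2k}e^{-o(R^4)}$.

Choose $w\in D_{\Lambda r}^k$ whose rescaled counting measure tends to $\sigma$. By (3.1),
$$J(w;z)\ge r^{-2k}e^{-o(R^4)}.\tag{5.1}$$

*Step 2. A lower bound for a Laplace transform.* Let $\chi=\chi_{\varepsilon r}$ and $\mathcal B=\prod_jD(w_j,\varepsilon r)$. Define
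$$\log\Theta=2\sum_j\Big[U^{\Xi^S}(z_j)-U^{\Xi^S*\chi}(w_j)+\Phi(w_j)-\Phi(z_j)\Big].$$
Apply (2.1) to $\mathbf 1_{\mathcal B}(\lambda_S)\,\Theta$. For fixed $\mathbf u$ and $X'$, use Jensen's inequality in the variable $w'\in\mathcal B$. The mean of $N\|(A_{j-1}-w_j')u_j\|^2$ exceeds its value at $w_j$ by at most $N\varepsilon^2r^2$. The mean of $\log|\det(X'-w'_j)|$ cancels the second term of $\log\Theta$. We get
$$\mathbb E\sum_{\lambda_S\in\mathcal B}\Theta\ \ge\ |\mathcal B|\,e^{-kN\varepsilon^2r^2}\,\frac{J(w;z)}{|V(z)|^2}\,\exp\Big(\frac1{|\mathcal B|}\int_{\mathcal B}\log|V(w')|^2dw'\Big).$$
The powers of $r$ in the two Vandermonde factors cancel. By (5.1) and the upper semicontinuity of the logarithm,
$$\mathbb E\sum_{\lambda_S\in\mathcal B}\Theta\ \ge\ \exp R^4\big[\mathcal L(\sigma)-\mathcal L(\gamma)-C\varepsilon-o(1)\big].\tag{5.2}$$

We next bound the sum in (5.2) from above. Let $\zeta=\sum_j(\delta_{z_j}-\delta_{w_j})*\chi$. Subharmonicity gives
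$$\log\Theta\le2\int\psi\,d\zeta-2\sum_{i\in S}U^\zeta(\lambda_i)+C\varepsilon^2R^4 .$$
The rescaled $\zeta$ has mass zero and bounded density, and it converges weakly to $(\gamma-\sigma)*\chi_\varepsilon$. So, in rescaled coordinates, $R^{-2}U^\zeta\to-\varphi*\chi_\varepsilon$ locally uniformly. For $\lambda_S\in\mathcal B$ this gives
$$\sum_{i\in S}U^\zeta(\lambda_i)=R^4\Big(-\int\varphi\,d\sigma+O(\varepsilon)+o(1)\Big).$$

Let $\eta$ be a smooth cutoff, equal to one on $D_{2\Lambda r}$ and supported in $D_{3\Lambda r}$. For every constant $b$,
$$\int\psi\,d\zeta=\int\eta U^\zeta\,d(\Xi-\nu)-\frac1{2\pi}\int(\psi-b)\big(2\nabla\eta\cdot\nabla U^\zeta+U^\zeta\Delta\eta\big).$$
Near the support of $\nabla\eta$, the function $R^{-2}U^\zeta$ is harmonic and tends to zero. Put
$$f=-2\varphi,\qquad Y_N=1+R^{-2}\big(\mathcal O(3\Lambda r)+\Xi(D_{3\Lambda r})\big).$$
We conclude that
$$R^{-4}\log\Theta\le\int f\,d(\mu_N-m)+2\int\varphi\,d\sigma+(C\varepsilon+o(1))Y_N .$$
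The number of terms in (5.2) is at most $(R^2Y_N)^k\le e^{o(R^4)Y_N}$. Moreover,
$$\mathcal L(\sigma)-\mathcal L(\gamma)-2\int\varphi\,d\sigma=-\mathcal L(\sigma-\gamma)=I(\mu).$$

By Lemma 4.3, the event $Y_N>M$ makes a negligible contribution for a large $M$ independent of $\varepsilon$. Letting $\varepsilon\to0$ gives
$$\liminf R^{-4}\log\mathbb E\Big[e^{R^4\int f\,d(\mu_N-m)};\ Y_N\le M\Big]\ge I(\mu).\tag{5.3}$$

*Step 3. Localization.* If $\mu'$ has finite rate and potential $\varphi'$, then
$$\int f\,d(\mu'-m)-I(\mu')=I(\mu)-\frac1{2\pi}\int|\nabla(\varphi'-\varphi)|^2 .$$
Let $\mathcal U$ be an open neighborhood of $\mu$. The last integral is bounded away from zero for $\mu'\notin\mathcal U$. By the upper bound and Varadhan's lemma [DZ], the event $\mu_N\notin\mathcal U$ contributes a strictly smaller exponent to (5.3).

For small $\mathcal U$, the quantity $\int f\,d(\mu_N-m)$ is close to $\int f\,d(\mu-m)=2I(\mu)$ on $\mathcal U$. Thus $\liminf R^{-4}\log\mathbb P(\mu_N\in\mathcal U)\ge-I(\mu)$. ∎

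## 6. Number Statistics

**Proof of Theorem 1.3.** (i) The set $\{\mu(\Omega)=0\}$ is closed. On it, approximating $f=-4h_\Omega$ by $C_c^\infty(\Omega)$ functions in (1.2) gives $I\ge2T(\Omega)/\pi$. This is the upper bound.

For the lower bound, take a smooth domain $\Omega'\supset\overline\Omega$ with $T(\Omega')$ close to $T(\Omega)$. The potential $2h_{\Omega'}$, extended by zero, defines a nonnegative measure that vanishes on $\Omega'$ and has rate $2T(\Omega')/\pi$.

Let $d=\operatorname{diam}\Omega$, and let $\mathcal C$ be a closed disk containing the $2d$-neighborhood of $\Omega$. For a large $M$ and any $\delta>0$, Theorem 1.2 gives
$$\mathbb P\big(\mu_N(\overline\Omega)<\delta,\ \mu_N(\mathcal C)<M\big)\ge e^{-(2T(\Omega')/\pi+o(1))R^4}.$$

It remains to remove the last $k<\delta R^2$ eigenvalues from $z_0+r\Omega$. We use isotropic averaging, as Thoma does for Coulomb gases [Th]. For fixed $\mathbf u$ and $X'$, the logarithm of the weight in (2.1) is $-N\sum|w_j|^2$ plus a function that is subharmonic in each $w_j$. Average each $w_j\in z_0+r\Omega$ over the annulus about it with radii $dr$ and $2dr$. By Jensen's inequality this loses at most a factor $e^{-CkR^2}$.

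These annuli avoid $z_0+r\Omega$, lie in $z_0+r\mathcal C$, and have larger area than $r\Omega$. Integrating over $w$ in (2.1), we find
$$\mathbb P\big(R^2\mu_N(\Omega)=k,\ \mu_N(\mathcal C)<M\big)\le e^{CkR^2}(MR^2)^k\,\mathbb P(\mu_N(\Omega)=0).$$
Sum over $k<\delta R^2$, and let $\delta\to0$ and $\Omega'\downarrow\Omega$.

(ii) Let $n(s)=\mu(D(0,s))$. The flux of $\nabla\varphi$ through the circle of radius $s$ is $2\pi(n(s)-s^2)$ for almost every $s$. Hence
$$I(\mu)\ge\int_0^\infty(n(s)-s^2)^2\,\frac{ds}s,$$
with equality for radial $\varphi$. Since $n$ is nondecreasing, each constraint forces
$$I\ge\Big|\int_1^{\sqrt a}(a-s^2)^2\,\frac{ds}s\Big|,$$
which is the stated rate. It is attained by taking $n(s)=a$ between $1$ and $\sqrt a$, and $n(s)=s^2$ elsewhere. Moving $a$ and the radius $1$ slightly puts this measure in the open set $\{\mu(D(0,1))>a\}$, respectively $\{\mu(\overline{D(0,1)})<a\}$. This gives the matching lower bound.

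(iii) Multiples of $f$ in (1.2) show that $I\ge a^2/2v$ on the closed event. The measure $m-a'\Delta f/(4\pi v)$ is nonnegative for $a'$ slightly larger than $a$. It lies in the interior of the event and has rate $a'^2/2v$. ∎

## 7. Extensions to Independent Entries

**Proof of Theorem 1.4.** The case $t=1$ is $A=0$, so let $t<1$. Write $X/\sqrt t=A+G$, where $A=\sqrt{s/N}\,(\xi_{ij})$ and $s=(1-t)/t$. The center becomes $z_0'=z_0/\sqrt t$ and the radius $r/\sqrt t$. We check the hypotheses of Section 1 outside an event whose probability is smaller than $e^{-MR^4}$ for every $M$.

For a fixed $N\times p$ matrix $W$ with $\|W\|\le1$, sub-Gaussianity gives $\mathbb Ee^{cN\|AW\|_2^2}\le e^{CNp}$. The set of such matrices has a $\frac12$-net of size $5^{2Np}$. Hence
$$\mathbb P\Big(\sum_{i\le p}s_i(A)^2\ge C_1p\Big)\le e^{-Np}.$$
Take $p=\lceil Nr^3\rceil$ and $K$ large. Off this event, fewer than $p$ singular values exceed $K$, and (A2) holds. Note that $Np\gg R^4$.

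The limiting singular value law of $A-z$ is classical [DS, BCh]. Its symmetrization has Stieltjes transform $iv/(|z|^2+v^2)$ at $i\eta$, where $v>\eta$ solves $v-\eta=sv/(|z|^2+v^2)$. Integrating in $\eta$, we have in probability
$$\frac1N\log\det H_A(z,\eta^2)\to\max_{v>0}\Big\{\log(|z|^2+v^2)-\frac{(v-\eta)^2}s\Big\}.\tag{7.1}$$

A deviation of fixed size in (7.1) has probability at most $e^{-cN^2}$, by the argument of [GZ]. Indeed, $x\mapsto\log(x^2+\eta^2)$ is a difference of two even convex Lipschitz functions, so Talagrand's inequality [T] applies when $\xi$ is bounded. Truncating a sub-Gaussian $\xi$ at a large constant changes $A$ by at most $\delta\sqrt N$ in Hilbert–Schmidt norm, outside an event of probability $e^{-cN^2}$.

Subtract $\eta^2$ from the limit in (7.1) and maximize. For $t|z|^2<1$ the maximum occurs at $\eta=tv$ and $v^2=1/t-|z|^2$. Since the bracket in (1.1) is concave in $q$, it follows that
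$$q_A(z)\to t(1-t|z|^2),\qquad\Phi(z)/N\to\tfrac12(t|z|^2-1-\log t),$$
again with deviations of probability at most $e^{-cN^2}$. This gives (A1). The third derivatives of $\Phi/N$ are bounded near $z_0'$, so taking second differences gives $\pi\nu'(z_0')/N\to t$ in the same sense. Thus $\pi(r^2/t)\,\nu'(z_0')\sim Nr^2$.

Since $R^4=o(N^2)$, we may let the tolerance in these limits tend to zero slowly. We obtain events of negligible complement on which every sequence of matrices $A$ satisfies the hypotheses of Theorems 1.2 and 1.3, with $R^2=Nr^2$. Bounds that hold along every such sequence hold uniformly over these events. Averaging over $A$ completes the proof. ∎

## 8. Appendix

The bracket in (1.1) is strictly concave in $q$. At its maximizer $\operatorname{Tr}H_B^{-1}\le N$, with equality if $q_B(z)>0$. By the envelope theorem, $\Phi_B(z)$ is continuously differentiable, with gradient $(B-z)H_B^{-1}$ in $B$. This gradient has Hilbert–Schmidt norm at most $\sqrt N$. In particular $\Phi_B$ is $N$-Lipschitz in $z$.

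The function $\Phi$ is subharmonic, being a continuous supremum of subharmonic functions. It equals $\log|\det(A-z)|$ for $|z|>\|A\|+1$. Hence $\Phi=U^\nu$, with $\nu$ of mass $N$.

**Lemma 8.1.** *Assume (A1) and (A2). There is $\varepsilon_1>0$ with the following property. Let $Nr^3\le k\le\varepsilon_1N$ and $|z-z_0|\le\varepsilon_1$. Let $B=A'+Y$, where $A'$ is a compression of $A$ of codimension at most $k$ and $\|Y\|_1\le k$. Then:*

*(a) $|q_B(z)-q_A(z_0)|\le C(k/N+|z-z_0|)$, and $q_B(z)\ge1/2K$.*

*(b) $|\Phi_B(z)-\Phi_{A'}(z)|\le C\|Y\|_1$.*

*(c) $|\Phi_B(z)-\Phi(z)|+|\nabla\Phi_B(z)-\nabla\Phi(z)|\le Ck$.*

*(d) $\Phi$ is smooth at $z$, its second and third derivatives are $O(N)$, and $\Delta\Phi\ge cN$.*

*Proof.* For $q\in[1/4K,2]$ the resolvent (3.5) is bounded. The first derivatives of $\log\det H_B$ in $z$ and $q$ are bounded multiples of traces of its blocks. These traces change by $O(k)$ under the compression, which changes the resolvent by rank at most $2k$. They change by $O(\|Y\|_1)$ when $Y$ is added. Their derivatives in $z$ and $q$, of any fixed order, are $O(N)$.

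By (A2), at least $3N/4$ singular values of $A-z$ are bounded by $C$. So $-\partial_q\operatorname{Tr}H_A^{-1}=\operatorname{Tr}H_A^{-2}\ge cN$. Solving $\operatorname{Tr}H_B^{-1}=N$ now gives (a), the gradient bound in (c), and the smoothness and upper bounds in (d).

Part (b) follows from $\|(B-z)H_B^{-1}\|\le1/(2\sqrt q)$. For the rest of (c), interlacing gives
$$|\log\det H_{A'}-\log\det H_A|\le Ck+C\sum_{i\le2k}s_i(A)\le Ck .$$

Finally, $\Phi$ dominates the function obtained by freezing $q=q_A(z)$ in (1.1), with equality at $z$. Therefore
$$\Delta\Phi(z)\ge2q\operatorname{Tr}\big[H_A(z,q)^{-1}H_{A^*}(\bar z,q)^{-1}\big].$$
Each of the two inverses dominates $c$ times a projection of rank at least $3N/4$. So the trace is at least $c^2N/2$. ∎
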